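\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\renewcommand{\S}{\mathbf{S}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Prescribing total mean curvatures]{Prescribing total mean curvatures in Cartan-Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in every dimension, the total mean curvatures of order $r\geq 7$ of a convex hypersurface in a Cartan-Hadamard manifold obey no constraint other than positivity. Up to any given error, they may be prescribed independently of one another, while the volume, the area, and the total mean curvatures of lower order are those of a given Euclidean convex body. The curvatures of orders $1$ through $6$ may also be raised at will. Consequently no Alexandrov-Fenchel inequality of order $r\geq7$ extends to Cartan-Hadamard manifolds, even with a smaller constant, nor does any which compares two orders between $1$ and $n-2$. Monotonicity under inclusion fails as well for $r\geq 7$, by an arbitrarily large factor.
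\end{abstract}

\maketitle

\section{Introduction}

For a convex hypersurface $\Gamma$ in a Riemannian $n$-manifold, and $0\leq r\leq n-1$, the \emph{total $r^{th}$ mean curvature} $\M_r(\Gamma)$ is the integral of the $r^{th}$ elementary symmetric function of its principal curvatures. Thus $\M_0$ is the area and $\M_{n-1}$ is the total Gauss-Kronecker curvature. We let $\M_{-1}$ be the enclosed volume. In $\R^n$ these quantities increase under inclusion, and satisfy the Alexandrov-Fenchel inequalities \cite{schneider}
\begin{equation}\label{eq:AF}
\M_r(\Gamma)^{\,n-1-k}\geq c\,\M_k(\Gamma)^{\,n-1-r},\qquad -1\leq k<r\leq n-1,
\end{equation}
where the best constant $c>0$ is attained by spheres. Ghomi and Spruck \cite{gs-mean} studied how much of this theory carries over to \emph{Cartan-Hadamard manifolds}, that is, complete simply connected manifolds with sectional curvature $K\leq0$. They proved that $\M_1$ is monotone there, and that so is every $\M_r$ along parallel hypersurfaces or when $K$ is constant.

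Several cases of \eqref{eq:AF} are known in these manifolds. For $r=0$ it is the Cartan-Hadamard conjecture, which has been settled recently \cite{cgw,openai,adnr}. For $(k,r)=(0,1)$ it holds with some constant \cite{hoffman-spruck}, and with the Euclidean constant when $n=3$ \cite{gs-minkowski,hong}. The case $r=n-1$ is a problem of Willmore-Saleemi \cite{willmore-saleemi} and Gromov \cite[p.~66]{bgs}. Affirmative answers have appeared for $n\leq3$, for hyperbolic space \cite{borbely}, and under nullity, pinching, or constancy assumptions on $K$ \cite{ghomi-nullity,ghomi-pinched,ghomi-stavroulakis}. In hyperbolic space the whole family of sharp quermassintegral inequalities is also available \cite{wei-zhang}. The closest published result in the negative direction that we know of is due to Dekster \cite{dekster}, who showed that $\M_{n-1}$ need not be monotone.

Our main result, Theorem \ref{thm:main}, shows that most of the Euclidean theory is lost. Starting from any convex hypersurface in $\R^n$, we construct one in a Cartan-Hadamard manifold with nearly the same volume and area. Its curvatures $\M_1,\dots,\M_6$ are close to any values at least as large as the original ones, and $\M_7,\dots,\M_{n-1}$ are close to any nonnegative values whatever. The threshold $7$ does not depend on $n$. It follows that \eqref{eq:AF} fails for every $c>0$ when $r\geq7$, and also when $1\leq k<r\leq n-2$ (Corollary \ref{cor:AF}). Moreover a convex hypersurface may enclose a Euclidean unit ball and yet have all of $\M_7,\dots,\M_{n-1}$ as small as we please (Corollary \ref{cor:monotone}). The only cases of \eqref{eq:AF} which can survive are therefore those with $r\leq6$, and either $k\leq0$ or $r=n-1$. We do not decide any of those cases here.

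The proof is a surgery on polytopes, where $\M_r$ is carried by the faces of codimension $r+1$. Section \ref{sec:convex} collects the facts on convex hulls and extension of metrics that we need. In Section \ref{sec:berger} we use Berger spheres to find, in each dimension $d\geq 8$, a submanifold whose convex hull has very small total Gauss-Kronecker curvature. In Section \ref{sec:main} this example is transplanted to the tip of an arbitrary polyhedral cone, and then spread along the faces of a polytope, so that each $\M_r$ may be adjusted without disturbing the others. The corollaries are derived in Section \ref{sec:applications}.

\section{Convex Sets}\label{sec:convex}

All manifolds below are smooth, and all convex sets are closed. A closed set is \emph{locally convex} if it meets all sufficiently small balls in convex sets. This holds for a smooth domain whose boundary has nonnegative second fundamental form. In a Cartan-Hadamard manifold, connected locally convex sets are convex, and distance from a convex set is a convex function \cite[Chap.~II]{bridson-haefliger}. The letter $C$ stands for positive constants which may change from line to line.

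Let $\Omega$ be a convex set in a Cartan-Hadamard $n$-manifold $M$. Its \emph{normal bundle} $\N\Omega$ consists of the pairs $(x,\nu)$, with $x\in\Omega$ and $\nu\in T_xM$ a unit vector, such that $\langle\nu,\exp_x^{-1}y\rangle\leq0$ for all $y\in\Omega$. The geodesic flow carries $\N\Omega$ to the normal fields of the outer parallel hypersurfaces of $\Omega$, which are $\mathcal C^{1,1}$ \cite[Lem.~2.6]{gs-total}. So $\N\Omega$ is a Lipschitz submanifold of the unit tangent bundle. Almost everywhere its tangent space has an orthonormal basis with horizontal and vertical components $(\alpha_ie_i,\beta_ie_i)$, where $e_1,\dots,e_{n-1}$ is an orthonormal basis of $\nu^\perp$ and $\alpha_i,\beta_i\geq0$. The ratios $\beta_i/\alpha_i\in[0,\infty]$ are the principal curvatures. For a Borel set $U$ we put
$$
\M_r(\Omega;U):=\int_{\{(x,\nu)\in\N\Omega\,:\,x\in U\}}\ \sum_{|I|=r}\ \prod_{i\in I}\beta_i\prod_{i\notin I}\alpha_i ,
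$$
and $\M_{-1}(\Omega;U):=|\Omega\cap U|$. These are the usual curvature measures \cite{zahle,fu}, and they depend only on $\Omega$ and the metric near $U$. We omit $U$ when $U=M$, and write $\G$ for the measure of top order. If $\Gamma=\partial\Omega$ is smooth then $\M_r(\Omega)=\M_r(\Gamma)$. On compact convex sets with interior points, $\M_r$ is continuous with respect to Hausdorff distance; see \cite{ghomi-continuity} and the proof of \cite[Cor.~4.1]{gs-mean}.

In Euclidean space, $\G(\Omega;U)$ is the spherical measure of the set of normals at points of $U$. For a convex polytope $P\subset\R^n$ and $r\geq0$,
\begin{equation}\label{eq:polytope}
\M_r(P)=\sum_{\operatorname{codim}F=r+1}\G(V_F)\,|F|,
\end{equation}
where $F$ ranges over faces, $V_F\subset\R^{r+1}$ is the cone of $P$ orthogonal to $F$, and vertices have $|F|=1$ \cite[Chap.~4]{schneider}.

For a closed submanifold $X\subset M$, let $\N^+X$ be the set of unit normals $(x,\nu)$ with $\langle\nu,\exp_x^{-1}y\rangle\leq0$ for all $y\in X$. Let $A_\nu$ be the shape operator of $X$, and set
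$$
\G^+(X):=\int_{\N^+X}|\det A_\nu|\,d\nu\,dx .
$$
The first lemma is a variant of observations of Kleiner \cite{kleiner} and Ghomi-Spruck \cite[Sec.~6]{gs-total} on convex hulls.

\begin{lemma}\label{lem:hull}
Let $\Omega$ be the closed convex hull of a closed set $Y\subset M$. Then $\G(\Omega;M\setminus Y)=0$. If $X\subset Y$ is a closed submanifold, then $\G(\Omega;X)\leq\G^+(X)$.
\end{lemma}

\begin{proof}
The part of $\N\Omega$ over $X$ lies in $\N^+X$. Two Lipschitz submanifolds of equal dimension have the same tangent spaces at almost all common points. This gives the second statement.

For the first, suppose that $\N\Omega$ has a tangent space at $(x,\nu)$ with all $\beta_i>0$. We need to show that $x\in Y$. Use normal coordinates centered at $x$. We claim that $\langle\nu,y\rangle\leq-c|y|^2$ for some $c>0$ and all $y\in\Omega$ near $x$. If not, there are nonzero $y_k\in\Omega$ with $y_k\to0$ and $\langle\nu,y_k\rangle=o(|y_k|^2)$. Put $B:=\operatorname{diag}(\alpha_i/\beta_i)$, and fix $\epsilon>0$ with $\epsilon\|B\|<1$. There are $(x_k,\nu_k)\in\N\Omega$ with
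$$
x_k=\epsilon By_k+o(|y_k|),\qquad \nu_k=\nu+\epsilon y_k+o(|y_k|).
$$
As $\langle\nu,x_k\rangle\leq0$, we obtain
$$
0\geq\langle\nu_k,\exp_{x_k}^{-1}y_k\rangle=\langle\nu_k,y_k-x_k\rangle+O(|y_k|^3)\geq\epsilon(1-\epsilon\|B\|)|y_k|^2+o(|y_k|^2),
$$
which is absurd. This proves the claim.

The function $h(y):=\langle\nu,y\rangle+c|y|^2/2$ is strictly convex near $x$, and $h\leq-c|y|^2/2$ on $\Omega$ there. Remove from $\Omega$ the small cap near $x$ on which $h>-\delta$. What remains is convex, since $h$ has no interior maximum along a geodesic. If $x\notin Y$ it also contains $Y$ for small $\delta$, contrary to the definition of $\Omega$.
\end{proof}

Under a conformal change $\tilde g=e^{2\varphi}g$, the curvature of a plane $\Pi$ becomes
\begin{equation}\label{eq:conformal}
\tilde K(\Pi)=e^{-2\varphi}\big(K(\Pi)-\operatorname{tr}_\Pi\nabla^2\varphi-|(\nabla\varphi)^\perp|^2\big),
\end{equation}
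where $\perp$ denotes the component orthogonal to $\Pi$. So $K\leq0$ is preserved when $\varphi$ is convex; compare \cite{lytchak-stadler}. We use this in the next two lemmas, which are akin to the extension results of \cite{pigola-veronelli} and the warping arguments of \cite{gromov-thurston}.

\begin{lemma}\label{lem:extend}
Let $\Omega$ be a compact, simply connected, locally convex subset of a possibly incomplete manifold with $K\leq0$. Then a neighborhood of $\Omega$ embeds isometrically in a Cartan-Hadamard manifold, in which $\Omega$ is convex.
\end{lemma}

\begin{proof}
The distance $d_\Omega$ from $\Omega$ is convex near $\Omega$. So for small $t$ the set $W:=\{d_\Omega\leq t\}$ is compact and locally convex, and it deformation retracts to $\Omega$. Hence $W$ is a CAT(0) space in its length metric \cite[Thm.~II.4.1]{bridson-haefliger}. For $o\in\Omega$ and $\epsilon>0$, the function $d_\Omega+\epsilon\dist_W(o,\cdot)^2$ is therefore strictly convex. Taking $\epsilon$ small and smoothing \cite{greene-wu}, we obtain a smooth convex function $h$ and $c>0$ with $\Omega\subset\{h<c\}$ and $\{h\leq2c\}$ compact in $\inte W$.

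Let $\varphi$ be a convex nondecreasing function of $h$ which vanishes for $h\leq c$, and differs from $-\log(2c-h)$ by a constant near $h=2c$. Then $e^{2\varphi}g$ is a complete metric with $K\leq0$ on the contractible manifold $\{h<2c\}$.
\end{proof}

Next let $e\in\R^d$ be a unit vector, $z:=\langle\cdot,e\rangle$, and $g_E$ be the Euclidean metric.

\begin{lemma}\label{lem:halfspace}
Let $X$ be a compact subset of a Cartan-Hadamard $d$-manifold. After a rescaling, a convex neighborhood of $X$ embeds isometrically in a Cartan-Hadamard manifold $N=(\{z>0\},g)$ of the following kind. Outside a compact set $B\supset X$ we have $g=e^{2\psi(z)}g_E$, where $\psi$ is convex and nonincreasing, $e^{\psi}=c/z$ for small $z$, and $\psi=0$ for large $z$.
\end{lemma}

\begin{proof}
Use normal coordinates with radial function $t$, and rescale so that $X\subset\{t<1\}$. With a cutoff function of $t$, form a convex combination $g'$ of the given metric and $g_E$, which equals the former for $t\leq2$ and the latter for $t\geq3$. By Gauss' lemma, $|\nabla t|=1$ for $g'$.

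Let $\varphi(t)$ vanish on $[0,1]$ and have a nondecreasing derivative on $[0,4)$, equal to $\lambda e^{\lambda t}$ on $[2,3]$ and to $2t/(16-t^2)$ near $4$. By \eqref{eq:conformal}, $e^{2\varphi}g'$ has $K\leq0$ for $t\leq2$ and $t\geq3$. For $2\leq t\leq3$, the expression in parentheses in \eqref{eq:conformal} is at most
$$
C(1+\varphi')-\min\{\varphi'',(\varphi')^2\}\leq C(1+\varphi')-\lambda\varphi',
$$
which is negative for large $\lambda$.

So $e^{2\varphi}g'$ is a Cartan-Hadamard metric on $\{t<4\}$, and is a multiple of the Poincar\'e metric outside a compact set. A M\"obius map turns it into a metric on $\{z>0\}$ which equals $(c/z)^2g_E$ outside a compact set $B$. Above $B$, replace $\log(c/z)$ by a convex nonincreasing function which is eventually constant. A dilation of the coordinates makes this constant zero.
\end{proof}

A hyperplane in $N\setminus B$ with Euclidean normal $\nu$ has principal curvatures $e^{-\psi}\psi'\langle\nu,e\rangle$. Consequently:
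\begin{equation}\label{eq:halfspaces}
\begin{gathered}
\text{a Euclidean half-space which contains $B$ in its interior, and whose}\\
\text{outward normal $\nu$ satisfies $\langle\nu,e\rangle\leq0$, is convex in $N$.}
\end{gathered}
\end{equation}

\section{Berger Spheres}\label{sec:berger}

This section produces submanifolds with small $\G^+$. We first construct a $4$-ball whose concentric spheres have curvature of size $-u^2$ around them, but total Gauss-Kronecker curvature of size at most $u^{7/2}$, where $u\to\infty$. Then we show that each additional dimension reduces $\G^+$ by a factor of $u$.

Let $\chi$ be a smooth convex function on $[0,3]$ with $\chi=0$ on $[0,2]$ and $\chi(3)=1$. On $[0,3)$ define $u$ and $f$ by
$$
u:=(1-\chi)^{-2/5},\qquad f''=u^2f,\quad f(0)=0,\quad f'(0)=1,
$$
and set $\kappa:=f'/f$ and $\mu:=u'/u$. Let $\theta_1,\theta_2,\theta_3$ be a left invariant orthonormal coframe of $\S^3$. On the ball $\{t<3\}\subset\R^4$ consider the metric
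$$
g_0:=dt^2+f(t)^2\big(\theta_1^2+\theta_2^2+u(t)^2\theta_3^2\big).
$$
It is hyperbolic for $t\leq2$, and so is smooth at the origin. Let $e_0=\partial_t,e_1,e_2,e_3$ be the corresponding orthonormal frame. The spheres $\{t=\text{const}\}$ have positive principal curvatures $\kappa,\kappa,\kappa+\mu$.

\begin{lemma}\label{lem:berger}
There is $c_0>0$ such that $g_0$ has curvature $K\leq-c_0u^2$. For $2\leq t<3$ we have $\kappa\leq C$ and $\mu\leq Cu^{5/2}$, and the sphere of radius $t$ has volume at most $Cu$.
\end{lemma}

\begin{proof}
Since $1-\chi$ is comparable to $3-t$, the function $u^2$ is integrable. So $f$ and $f'$ are bounded. Also $\mu=\frac25\chi'u^{5/2}$. This gives the last sentence.

For the curvature we may assume that $t\geq2$. Then $f^2\geq\sinh^22>13$. Since $f''\geq f$, we have $(f')^2\geq1+f^2$, and so $\kappa\geq1$. Put $v:=(u^2-1)/f^2$. Convexity gives $\chi\leq\chi'$, whence
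$$
u^2-1\leq\frac{\chi}{1-\chi}\leq\frac52\mu,\qquad\text{and so}\qquad \mu\geq5v .
$$
Differentiating $u$ twice yields $u''/u\geq\frac72\mu^2$.

The sphere of radius $t$ is a Berger sphere. Its intrinsic curvature operator is diagonal, with entries $(4-3u^2)/f^2$ on $e_1\wedge e_2$ and $u^2/f^2$ on $e_1\wedge e_3$ and $e_2\wedge e_3$ \cite[Sec.~4.4]{petersen}. So the Gauss and Riccati equations give
\begin{align*}
K_{12}&=\frac{4-3u^2-(f')^2}{f^2}\leq-1-3v, & K_{01}=K_{02}&=-u^2,\\
K_{13}=K_{23}&=\frac{u^2-(f')^2}{f^2}-\kappa\mu\leq-1-4v, & K_{03}&=-\frac{(uf)''}{uf}\leq-u^2-\frac72\mu^2 .
\end{align*}
The shape operator of the sphere is $\kappa I+\mu\,e_3\otimes e_3$. Intrinsically, $e_3$ is a Killing field whose covariant derivative is $u/f$ times a quarter turn of the plane of $e_1,e_2$. By the Codazzi equation, the only other components of the curvature tensor are therefore
$$
(R_{2310},R_{3120},R_{1230})=\pm\frac{u\mu}{f}\,(1,1,-2).
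$$

Write the unit bivector of a plane as $\sum\omega_k\,e_i\wedge e_j+\sum\eta_k\,e_k\wedge e_0$, where $(i,j,k)$ is cyclic. Then $\sum\omega_k\eta_k=0$. So, as in Berger's estimate for mixed curvatures \cite{berger}, the off-diagonal terms contribute to the curvature of the plane at most
$$
6\frac{u\mu}{f}|\omega_3\eta_3|\leq\frac72\mu^2\eta_3^2+\frac{18}{7}\frac{u^2}{f^2}\,\omega_3^2\leq\frac72\mu^2\eta_3^2+\frac{18}{7}\Big(v+\frac1{13}\Big)\omega_3^2 .
$$
Adding the diagonal terms, and using $u^2\geq1+v$, we find that
$$
K\leq-\tfrac37(1+v)\leq-\tfrac37\,u^2/f^2 .
$$
Since $f$ is bounded, we are done.
\end{proof}

\begin{proposition}\label{prop:small}
For every $d\geq8$ and $\epsilon>0$ there is a Cartan-Hadamard $d$-manifold which contains a closed submanifold $X$ with $\G^+(X)<\epsilon$.
\end{proposition}

\begin{proof}
Let $j:=d-4$, and fix $2<t_0<t_1<t_2<3$. Choose $\epsilon_0>0$ with $j\epsilon_0^2=c_0/2$, and a cutoff function $0\leq\zeta(t)\leq1$ which vanishes near $0$ and equals $1$ for $t\geq2$. Define the symmetric tensor
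$$
S:=\epsilon_0\,\zeta u\,(e_1^*\otimes e_1^*-e_2^*\otimes e_2^*),
$$
whose operator norm is $\|S\|\leq\epsilon_0u$. Set $b:=\sqrt j\,\epsilon_0u(t_2)$. For small $\ell>0$, equip $\{t\leq t_2\}\times\{w\in\R^j:|w|\leq2b\ell^2\}$ with the metric
$$
g:=g_w+|dw|^2,\qquad g_w:=\Big(1+\ell^{-2}\sum_{a=1}^ja^2w_a^2\Big)g_0+2\Big(\sum_{a=1}^jw_a\Big)S .
$$
In the first three steps $\ell\to0$, while $t_0,t_1,t_2$ stay fixed.

\emph{Step 1: $g$ has $K\leq0$.} We have $g_w\to g_0$ smoothly, and uniformly in $w$. The slices $\{w=\text{const}\}$ have parallel normal fields $\partial_a$, with second fundamental forms
$$
A_a=\tfrac12\partial_ag_w=S+y_ag_0,\qquad y_a:=\ell^{-2}a^2w_a ,
$$
where $y_a$ is bounded. Let $\Pi$ be a plane tangent to a slice, and $s_1,s_2$ be the eigenvalues of $S|_\Pi$. Then $(s_1+y_a)(s_2+y_a)\geq-\|S\|^2$. So Gauss' equation gives
$$
K(\Pi)\leq-c_0u^2+j\epsilon_0^2u^2+o(1)\leq-c_0/4 .
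$$
Components of the curvature tensor with exactly one index in the $w$ directions are bounded, by the Codazzi equation. The curvature operator annihilates $\partial_a\wedge\partial_{a'}$, because the fibers $\{x\}\times\R^j$ are flat and totally geodesic, and the shape operators of the slices commute. On bivectors $\xi\wedge\partial_a$, with $\xi$ tangent to the slices, the curvature form is $-\frac12\partial_a\partial_{a'}g_w+O(1)\leq-\ell^{-2}+O(1)$.

Now take any plane. Let $\omega$ be the component of its bivector tangent to the slice, which is decomposable, and let $\eta$ be the mixed component. Its curvature is at most
$$
-\tfrac{c_0}{4}|\omega|^2+C|\omega||\eta|-(\ell^{-2}-C)|\eta|^2\leq0 .
$$

\emph{Step 2: extension.} The set $W:=\{t\leq t_1,\ |w|\leq b\ell^2\}$ is locally convex. Indeed, the second fundamental form of the wall $\{t=t_1\}$ is positive on the sphere directions and has no other entries. That of the wall $\{|w|=b\ell^2\}$ is positive in the $w$ directions, has no mixed entries, and on the slices equals
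$$
\sum_a\frac{w_a}{|w|}A_a\geq\big(b-\sqrt j\,\|S\|\big)g_0\geq0 .
$$
So by Lemma \ref{lem:extend}, $W$ is a convex subset of a Cartan-Hadamard manifold. Let
$$
X:=\{t=t_0,\ w=0\}.
$$
From now on $u,\kappa,\mu$ are evaluated at $t_0$, and $\sigma:=\epsilon_0u$.

\emph{Step 3: chords of $X$.} Fix $s>0$ and $i\in\{1,2\}$. Given $p\in X$, follow the integral curve of $e_i$ from $p$ for time $s\ell$, and let $(x,w)$ be the unit speed geodesic from $p$ to the resulting point. It stays in $W$, has length $s\ell+o(\ell)$, and satisfies
$$
\ddot w_a=A_a(\dot x,\dot x),\qquad \nabla^{g_w}_{\dot x}\dot x=-2\sum_a\dot w_aA_a\dot x .
$$
Since $w$ vanishes at both ends, the first equation gives $\dot w=O(\ell)$. So $x$ has acceleration $O(\ell)$ with respect to $g_0$, and $\dot x=e_i+o(1)$. Hence
$$
\ddot t=\kappa+o(1),\qquad \ddot w_a=\pm\sigma+\ell^{-2}a^2w_a+o(1),
$$
with the upper sign for $i=1$ and the lower sign for $i=2$. Solving these boundary value problems, we find, uniformly in $p$, that
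$$
\dot t(0)=-\frac{\kappa s}{2}\,\ell+o(\ell),\qquad \dot w_a(0)=\mp\,\sigma\,\frac{\tanh(as/2)}{a}\,\ell+o(\ell).
$$
If $\nu=\nu_0\partial_t+\sum\nu_a\partial_a$ lies in $\N^+X$ at $p$, then $\nu_0\dot t(0)+\sum\nu_a\dot w_a(0)\leq0$ for both values of $i$. Therefore
\begin{equation}\label{eq:chord}
\sigma\Big|\sum_{a=1}^j\nu_a\frac{\tanh(as/2)}{a}\Big|\leq\frac{\kappa s}{2}+o(1).
\end{equation}

\emph{Step 4: conclusion.} The functions $\tanh(as/2)$, $1\leq a\leq j$, are linearly independent, since $1-\tanh(as/2)\sim2e^{-as}$ as $s\to\infty$. So there are $j$ values of $s$, depending only on $j$, at which the linear forms in \eqref{eq:chord} are independent. Thus, once $\ell$ is small enough,
$$
|(\nu_1,\dots,\nu_j)|\leq C/u\quad\text{on }\N^+X ,
$$
where $C$ does not depend on $t_0$. So each fiber of $\N^+X$ has measure at most $Cu^{-j}$. The eigenvalues of $A_\nu$ are $\nu_0\kappa\pm\sigma\sum\nu_a$ and $\nu_0(\kappa+\mu)$. Hence $|\det A_\nu|\leq Cu^{5/2}$ on $\N^+X$ by Lemma \ref{lem:berger}. As $|X|\leq Cu$, we obtain
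$$
\G^+(X)\leq Cu^{7/2-j}.
$$
Since $j\geq4$, this tends to $0$ as $t_0\to3$.
\end{proof}

\section{The Prescription Theorem}\label{sec:main}

We now turn to the main result. It says that, apart from a possible lower bound when $r\leq6$, each $\M_r$ with $r\geq1$ may be chosen freely.

\begin{theorem}\label{thm:main}
Let $\Omega_0\subset\R^n$, $n\geq2$, be a compact convex set with interior points. Let $m_{-1},\dots,m_{n-1}$ be nonnegative numbers such that
$$
m_r=\M_r(\Omega_0)\ \text{ for }r=-1,0,\qquad\text{and}\qquad m_r\geq\M_r(\Omega_0)\ \text{ for }1\leq r\leq6 .
$$
Then for every $\epsilon>0$ there is a Cartan-Hadamard $n$-manifold containing a smooth strictly convex hypersurface $\Gamma$ with
$$
|\M_r(\Gamma)-m_r|<\epsilon\qquad\text{for all }-1\leq r\leq n-1 .
$$
Furthermore, $\Gamma$ may be chosen to enclose an isometric copy of any given compact subset of the interior of $\Omega_0$.
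\end{theorem}

The proof needs two lemmas. The first changes the total curvature of a cone by modifying only its tip.

Let $V\subset\R^d$, $d\geq2$, be a convex polyhedral cone which has interior points and contains no lines. The interiors of $V$ and of its dual cone $V^*$ intersect. Otherwise some $v\neq0$ would be nonnegative on $V$ and nonpositive on $V^*$, so that $v\in V^*$ and $|v|^2\leq0$. Fix a unit vector $e$ in this intersection, and let $z:=\langle\cdot,e\rangle$. Then $z$ is nonnegative and proper on $V$.

\begin{lemma}\label{lem:corner}
Let $m>0$, and assume that $m\geq\G(V)$ if $d\leq7$. Then there is a Cartan-Hadamard $d$-manifold $N$, which contains a Euclidean neighborhood of a half-space $H=\{z\geq z_1\}$ with $0<z_1<1$, and a convex set $D\subset N$ such that:
\begin{enumerate}
\item[(i)] $D\cap H\subset V$, $D$ coincides with $V$ on $\{z\geq1\}$, and the rest of $D$ is bounded;
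\item[(ii)] $D\cap H$ meets $\partial V$ only where $z\geq1$;
\item[(iii)] $\G(D)=m$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $d\geq8$, take $X$ from Proposition \ref{prop:small} with $\G^+(X)<m/2$, and place it in a manifold $N$ as in Lemma \ref{lem:halfspace}. Note that $\G^+$ is invariant under rescaling. Let $H=\{z\geq z_1\}$ lie above $B$, in the interior of the Euclidean part of $N$. If $d\leq7$, take any such $N$ and $H$, and let $X$ be a point of $\inte H$.

Translate $V$ so far in the direction $-e$ that its apex $o$ satisfies $z(o+e)<0$, and $B\cup X\subset\inte(V+e)$. For large $T$, let $V_T:=V\cap\{z\geq T\}$, and let $V'$ be the cone with apex $o+e$ over $V\cap\{z=T\}$. Then $V+e\subset V'$, $V_T\subset V'$, and $V'\cap\{z<T\}\subset\inte V$. Both $V$ and $V'$ contain rays in the direction $e$. So by \eqref{eq:halfspaces},
$$
D^+:=V\cap V'\cap\{z\geq z_*\}
$$
is convex in $N$ for small $z_*>0$. Let $D^-\subset D^+$ be the closed convex hull of $X\cup V_T$.

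If $d\leq7$, then $D^-$ is a Euclidean convex set with the same recession cone as $V$, and so $\G(D^-)=\G(V)\leq m$. Suppose that $d\geq8$. The curvature $\G$ of $D^-$ vanishes on $\{z>T\}$, where $D^-$ is a cone. So Lemma \ref{lem:hull} gives
$$
\G(D^-)\leq\G^+(X)+\G(D^-;\{z=T\}).
$$
Let $\nu$ be a normal of $D^-$ at a point $y$ with $z(y)=T$. Then $\nu$ is nonpositive on $V-o$. As $D^-$ is connected, it contains a point $y'$ of the bounded set $V\cap\{z=z_1\}$. So $\langle\nu,y-o\rangle\geq\langle\nu,y'-o\rangle\geq-C$, while $|y-o|\geq T$. Hence the maximum of $\nu$ over the unit vectors of $V-o$ lies in $[-C/T,0]$. The measure of the set of such $\nu$ tends to $0$ as $T\to\infty$. So again $\G(D^-)\leq m$, once $T$ is fixed and large.

On the other hand, $\G(D^+)\to\infty$ as $z_*\to0$. Indeed the face of $D^+$ in $\{z=z_*\}$ lies on a horosphere, with principal curvatures $1/c$, and its area tends to infinity. Fix $z_*$ so that $\G(D^+)\geq m$. The convex sets
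$$
D^+\cap\{\dist(\cdot,D^-)\leq s\},\qquad s\geq0,
$$
move continuously from $D^-$ to $D^+$, and all coincide with $V$ on $\{z\geq T\}$. One of them, which we call $D$, has $\G(D)=m$. Finally, move $o$ back to the origin and rescale so that the level $T$ becomes $\{z=1\}$.
\end{proof}

Define $\phi\colon N\to\R$ by $\phi:=2-z$ on $H$, and $\phi:=2-z_1+\dist(\cdot,H)$ elsewhere. It is convex, since it is affine near $H$ and $H$ is convex. The set $D\cap\{\phi>0\}$ is bounded, and $D=V$ on $\{\phi\leq1\}$.

Let $Q\subset\R^q$ be a compact convex domain with smooth boundary, and $\rho$ be the signed distance from $\partial Q$, negative inside. Let $N_\delta$ denote $N$ with its metric multiplied by $\delta^2$. Then
$$
D^\delta:=\big\{(p,x)\in D\times\R^q:\ \phi(p)+\rho(x)/\sqrt\delta\leq0\big\}
$$
is a convex subset of $N_\delta\times\R^q$. Its part where $\phi>0$ lies over the interior of $Q$. When $q=0$, we set $D^\delta:=D\subset N_\delta$ and $|Q|:=1$. The same definitions apply to the trivial model $(N,D,\phi)=(\R^d,V,2-z)$, and yield a set $V^\delta$. The next lemma holds for $V^\delta$ as well.

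\begin{lemma}\label{lem:face}
As $\delta\to0$, $\M_r(D^\delta;\{\phi>0\})$ converges to $\G(D)|Q|$ if $r=d-1$, and to $0$ for all other $r\geq-1$.
\end{lemma}

\begin{proof}
The volume clearly tends to $0$, so let $r\geq0$. Fix $b>\max_D\phi$. Over $Q_\delta:=\{\rho<-b\sqrt\delta\}$, the set $D^\delta$ is a product. So this region contributes $\delta^{d-1-r}\M_r(D;\{\phi>0\})|Q_\delta|$ if $r\leq d-1$, and nothing if $r\geq d$. This has the stated limit. It remains to show that the contribution of $Q\setminus Q_\delta$ tends to $0$.

Consider the convex set $E:=\{(p,\tau)\in D\times\R:\phi(p)\leq\tau\}$ and the region $Z:=\{\phi>0,\ \tau\leq b\}$, which meets $E$ in a bounded set. For $L\geq1$ let $E_L$ and $Z_L$ be their images under $(p,\tau)\mapsto(p,L\tau)$. We claim that
\begin{equation}\label{eq:stretch}
\M_s(E_L;Z_L)\leq CL\quad\text{for }0\leq s<d,\qquad \M_d(E_L;Z_L)\leq C/L .
\end{equation}
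Let $(\nu_p,\nu_\tau)$ be a unit normal of $E$ at a point of $Z$. Then $\nu_\tau\leq0$. Since $E$ contains a point with $\tau=-1$, at a bounded distance, we have $|\nu_\tau|\leq C|\nu_p|$. So $\lambda:=|(\nu_p,\nu_\tau/L)|$ lies in $[1/C,1]$.

The stretching map preserves the Levi-Civita connection. So it divides the second fundamental form by $\lambda$, multiplies the area element by $L\lambda$, and does not decrease the first fundamental form. As the second fundamental form is nonnegative, the density of $\M_s$ is multiplied by at most $L\lambda^{1-s}$. The density of $\M_d$ is multiplied by exactly $L^{-1}\lambda^{-d-1}$. These are statements about individual tangent spaces of the normal bundle, and by continuity they remain true where some principal curvatures are infinite. This proves \eqref{eq:stretch}.

Now take $L=\delta^{-1/2}$ and scale $E_L$ by the factor $\delta$. This multiplies $\M_s$ by $\delta^{d-s}$. So by \eqref{eq:stretch}, all curvature measures of the scaled set in the scaled region are at most $C\sqrt\delta$. Over $Q\setminus Q_\delta$, the set $D^\delta$ is the preimage of this scaled set under $(p,x)\mapsto(p,-\rho(x))$. Its principal curvatures are those of the scaled set, together with $q-1$ others which are bounded by the principal curvatures of the level sets of $\rho$. These level sets have bounded curvature and area near $\partial Q$. Hence $Q\setminus Q_\delta$ contributes $O(\sqrt\delta)$ to each $\M_r$.
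\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After changing the numbers $m_r$ slightly, we may assume by continuity that $\Omega_0$ is a polytope $P$, and that all $m_r>0$. By \eqref{eq:polytope}, we may assign a number $m_F>0$ to each face $F$ of codimension at least $2$, so that $m_F\geq\G(V_F)$ when the codimension is at most $7$, and
\begin{equation}\label{eq:target}
\sum_{\operatorname{codim}F=r+1}m_F|F|=m_r,\qquad 1\leq r\leq n-1 .
\end{equation}
In the relative interior of each of these faces choose a smooth compact convex domain $Q_F$, with $|Q_F|$ close to $|F|$. If $F$ is a vertex, let $Q_F:=F$.

We treat the faces one at a time, in order of nondecreasing dimension. At each stage we will have a compact convex set $\Omega$ in a Cartan-Hadamard manifold, and a compact convex set $P'\subset P$, with the following properties.
\begin{enumerate}
\item[(a)] A neighborhood of $P'$ in $\R^n$ is isometrically embedded in the manifold, so that $P'\subset\Omega$, and $\Omega$ coincides with $P'$ near $P'\cap\partial P$.
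\item[(b)] $P'$ coincides with $P$ outside a small neighborhood of the faces treated so far.
\end{enumerate}
Initially $\Omega=P'=P$. For an untreated face $F$, the set $Q_F$ is disjoint from all treated faces. So we may arrange in (b) that $P'=P$ near $Q_F$.

Let $F$ be the next face, $d$ be its codimension, and $q:=n-d$. Choose coordinates $(p,x)\in\R^d\times\R^q$ so that $F\subset\{p=0\}$ and $P\subset V\times\R^q$, where $V:=V_F$. Let $Q:=Q_F$, and take $D$ from Lemma \ref{lem:corner} with $m=m_F$. We identify the Euclidean part of $N_\delta$ with a subset of $\R^d$, by dilation, so that $\phi=2-z(p)/\delta$ there.

\emph{Cutting.} Remove from $P'$ the points where
$$
z(p)<2\delta+\sqrt\delta\,\rho(x),
$$
and call the resulting convex set $P''$. If $q=0$, remove nothing. As $\delta\to0$, the removed set lies in an arbitrarily small neighborhood of $P'\cap F$. So by (a) we may remove it from $\Omega$ as well. The remainder $\Omega''$ is convex, since the cut is defined by a convex function. By locality, and continuity of $\M_r$ in $\R^n$,
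\begin{equation}\label{eq:cut}
\M_r(\Omega'')-\M_r(\Omega)=\M_r(P'')-\M_r(P')\to0 .
\end{equation}
The part of $P''$ where $\phi>0$ lies within distance $O(\delta)$ of $Q$. So $\Omega''$ coincides there with $V^\delta$.

\emph{Gluing.} Delete from $\Omega''$ the portion of this part where $\phi>1/2$, and attach $D^\delta\cap\{\phi\geq1/2\}$ in its place. The two sets $D^\delta$ and $V^\delta$, and their ambient metrics, agree near $\{\phi=1/2\}$. So thin neighborhoods of the two pieces fit together into a manifold with $K\leq0$, in which the new set $\hat\Omega$ is compact and locally convex. It is the union of two convex pieces along a convex face, and hence is simply connected. By Lemma \ref{lem:extend}, $\hat\Omega$ is a convex subset of a Cartan-Hadamard manifold.

Let $\hat P$ be the set of $(p,x)\in P''$ with $p/\delta\in D\cap H$. By parts (i) and (ii) of Lemma \ref{lem:corner}, the pair $(\hat\Omega,\hat P)$ satisfies (a) and (b). Furthermore,
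$$
\M_r(\hat\Omega)-\M_r(\Omega'')=\M_r(D^\delta;\{\phi>0\})-\M_r(V^\delta;\{\phi>0\}).
$$
So by \eqref{eq:cut} and Lemma \ref{lem:face}, as $\delta\to0$,
$$
\M_r(\hat\Omega)-\M_r(\Omega)\to
\begin{cases}
\big(m_F-\G(V_F)\big)|Q_F|,& r=d-1,\\
0,& r\neq d-1 .
\end{cases}
$$
We fix $\delta$ small, and pass to the next face.

When all faces have been treated, \eqref{eq:polytope} and \eqref{eq:target} show that $\M_r(\Omega)$ is as close to $m_r$ as we wish, for every $r$. By (b), $\Omega$ contains the given compact set. Finally, smooth the strictly convex function $d_\Omega+\eta\dist(o,\cdot)^2$ as in Lemma \ref{lem:extend}, with $\eta$ small. Suitable level sets are smooth strictly convex hypersurfaces which enclose $\Omega$ and converge to $\partial\Omega$. By continuity of $\M_r$, one of them is the desired hypersurface $\Gamma$.
\end{proof}

\section{Applications}\label{sec:applications}

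We return to the questions raised in the introduction. By the Hoffman-Spruck inequality \cite{hoffman-spruck}, the area of a closed hypersurface in a Cartan-Hadamard manifold gives a lower bound for its total absolute mean curvature, with a constant depending only on $n$. One might expect the other inequalities \eqref{eq:AF} to hold for convex hypersurfaces in this weaker form. They do not.

\begin{corollary}\label{cor:AF}
Let $-1\leq k<r\leq n-1$. Suppose that $r\geq7$, or that $1\leq k<r\leq n-2$. Then there is no $c>0$ such that \eqref{eq:AF} holds for all smooth strictly convex hypersurfaces in all Cartan-Hadamard $n$-manifolds.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} to the unit ball $\Omega_0$, keeping all but one of the numbers $m_i$ at their Euclidean values. If $r\geq7$, take $m_r=0$. In the other case, let $m_k\to\infty$.
\end{proof}

The quadratic inequalities $\M_r^2\geq c\,\M_{r-1}\M_{r+1}$, $0\leq r\leq n-2$, fail in the same way: let $m_{r+1}\to\infty$.

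Ghomi and Spruck showed that $\M_1$ is monotone for nested convex hypersurfaces \cite[Cor.~4.1]{gs-mean}. They also showed that each $\M_r$ of a geodesic sphere is at least that of the Euclidean sphere with the same radius \cite[Cor.~4.7]{gs-mean}. Dekster's examples \cite{dekster} rule out an extension of the first result to $r=n-1$. The next corollary shows that from order $7$ on, monotonicity cannot be restored by any constant factor, and the second result has no analogue for convex hypersurfaces with a given inradius.

\begin{corollary}\label{cor:monotone}
For every $n\geq8$ and $\epsilon>0$, there is a Cartan-Hadamard $n$-manifold containing a smooth strictly convex hypersurface $\Gamma$ which encloses a Euclidean unit ball, and satisfies
$$
\M_r(\Gamma)<\epsilon\qquad\text{for all }7\leq r\leq n-1 .
$$
The quantities $\M_{-1}(\Gamma),\dots,\M_6(\Gamma)$ may be kept within $\epsilon$ of those of the unit sphere in $\R^n$.
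\end{corollary}

\begin{proof}
In Theorem \ref{thm:main}, let $\Omega_0$ be a ball of radius slightly greater than $1$. Take $m_r=\M_r(\Omega_0)$ for $r\leq6$, and $m_r=0$ for $r\geq7$.
\end{proof}

The number $7$ enters the proof of Theorem \ref{thm:main} only through Proposition \ref{prop:small}. So the argument also gives a general implication. Suppose that, for some $n$ and some $1\leq r\leq n-1$, a bound of the form \eqref{eq:AF} with $k\leq0$ holds in all Cartan-Hadamard $n$-manifolds. Then $\G^+$ is bounded away from zero on closed submanifolds of Cartan-Hadamard manifolds of dimension $r+1$. We do not know whether the converse holds for $2\leq r\leq6$.

\end{document}
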